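# Robust first-order transitions in disordered quantum and classical lattice models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that first-order phase transitions survive weak quenched disorder in $d\ge3$ dimensions, with no symmetry between the coexisting phases and no symmetry of the disorder. The result holds at zero and low temperature for classical models obeying the Peierls condition, under arbitrary weak local perturbations that may be both random and quantum. This confirms a prediction of Imry and Wortis for this class of transitions. As examples, we establish ferromagnetism in quantum random-field Ising models, and a nonzero latent heat in the random-bond Potts model with many states. The proof rests on the quantum Peierls condition of Yin and Lucas, which we verify by averaging the disorder on one side of a domain wall. It needs no spectral gap, cluster expansion or renormalization group.

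*Introduction.*— At a first-order transition two phases coexist, and the density, magnetization or energy jumps. Real samples contain impurities, which favor one phase in some places and the other phase elsewhere. To see why this matters, take qubits on $\mathbb Z^d$ with

$$H=-J\sum_{\langle ij\rangle}Z_iZ_j-\sum_i(h+\xi_i)Z_i+V,\tag{1}$$

where the $\xi_i$ are independent and identically distributed (iid) of size $\epsilon\ll J$, and $V$ is a sum of local terms of the same size. At $\epsilon=0$ the ground-state magnetization jumps at $h=0$. A droplet of radius $R$ costs surface energy $JR^{d-1}$ and can gain $\epsilon R^{d/2}$ from the disorder. From this comparison Imry and Ma [1], and Imry and Wortis [2] for general first-order transitions, predicted that weak disorder removes the jump in $d\le2$ and preserves it in $d\ge3$.

The first half of the prediction is a general theorem, for both classical [3] and quantum [4] systems. The second half is known for the classical random-field Ising model [5,6]. Ding and Zhuang [7] gave a short proof that also covers the random-field Potts model and has since been generalized [8]. These proofs assume a symmetry that exchanges the phases and preserves the law of the disorder. A generic transition has no such symmetry. Without disorder, asymmetric transitions are described by Pirogov–Sinai theory [9] and its quantum extension [10]. Zahradník outlined a version for classical random systems [11], but we know of no complete general proof without symmetry, classical or quantum.

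In this letter we give one. Take a classical model with $p$ ground states obeying the Peierls condition, and add arbitrary iid local operators of strength $\epsilon$. For $d\ge3$, and small $\epsilon$ and temperature $T\ge0$, there is a value of $p-1$ tuning fields at which all $p$ phases coexist. The disorder-averaged free energy has a kink there (Theorem C.3 and Corollary C.4). The same argument treats the temperature-driven transition of the random-bond Potts model (Theorem D.1).

Our starting point is the *quantum Peierls condition* (QPC) of Yin and Lucas [12], which builds on [13]. They show that a domain wall is exponentially unlikely in the ground state if every state that nearly contains it has high energy, whether or not the system is gapped. They obtain this energy barrier from a symmetry. We obtain it without one, and extend their bottleneck estimate to $T>0$.

*Formalism.*— We outline the argument for (1); complete proofs are in the supplementary material. Let $F_\pm(A)$ be the free energy of a region $A$ whose boundary spins are frozen to $\pm$. In a volume $\Lambda$ with $+$ boundary, a wall of area $\ell$ around a droplet $B$ costs

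$$\Delta\approx2J\ell+F_+(\Lambda\setminus B)+F_-(B)-F_+(\Lambda).\tag{2}$$

The QPC asks that $\Delta\ge J\ell$. Each term of $V$ changes only a few spins, so removing the wall takes of order $\ell$ steps, all at high energy. The probability of the wall is then small enough to be summed over its $e^{O(\ell)}$ shapes.

The difficulty is to verify the QPC for all shapes at once, since concentration bounds for a single shape are too weak for a union bound. The usual remedy is to compare each droplet with coarser versions of itself [14]. This requires the difference between droplets $B$ and $B'$ to fluctuate like a sum over $B\triangle B'$. There is no evident reason for $F_-(B)$ to behave this way, since moving the boundary can change the state deep inside.

We avoid this problem by gluing. Two regions with $+$ boundaries can be joined cheaply:

$$F_+(\Lambda)\le F_+(\Lambda\setminus B)+F_+(B)+O(\epsilon\ell).\tag{3}$$

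Averaging (3) over the disorder inside $B$ alone gives

$$F_+(\Lambda\setminus B)\ge\mathbb E[F_+(\Lambda)\mid\text{disorder outside }B]-\mathbb EF_+(B)-O(\epsilon\ell).\tag{4}$$

Averaging outside $B$ gives a similar bound for $F_-(B)$. Lower bounds are all that (2) requires. The random terms are now conditional expectations of fixed free energies, as in [3], and their increments are martingales over $B\triangle B'$. So the coarse-graining applies. What remains is to match the *mean* free energies of the two phases up to a small multiple of $\ell$. We do this by induction on the volume, tuning $h$ at every scale.

*Applications.*— If the law of $\xi_i$ is symmetric and the terms of $V$ respect the spin flip, then (1) is ferromagnetic at $h=0$ in every $d\ge3$. This includes Gaussian fields and non-stoquastic $V$. Without these symmetries the jump persists at a shifted field. Sites may also carry extra levels on which the classical model acts trivially, so the coexisting phases may themselves be gapless.

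The clean $q$-state Potts model has a first-order transition at large $q$ [15]. Cardy and Jacobsen [16] predicted that it survives weak bond disorder in three dimensions. We prove this for large $q$, with an allowed disorder strength independent of $q$.

*Outlook.*— Together with [3,4], these results show that two is the critical dimension for the rounding of transitions in the Peierls regime. They do not cover weakly first-order transitions outside that regime. For $p>2$ we construct a point where all phases coexist, but not the surfaces of partial coexistence that should emerge from it.

# Supplementary material

## Appendix A: Classical models and their contours

Throughout, $d\ge3$ and distances are in the $\ell^\infty$ norm. Sites at distance 1 are *adjacent*, and connectedness refers to this relation. A finite set is *solid* if its complement is connected. We write

$$Q_x=\{y:|y-x|\le1\},\qquad\partial X=\{x\in X:\operatorname{dist}(x,X^c)\le2\}.$$

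For disjoint $X,Y$, let $b(X,Y)$ count the pairs in $X\times Y$ at distance at most 2, and put $b(X)=b(X,X^c)$. The isoperimetric inequality gives $|X|^{1-1/d}\le Cb(X)$.

Constants $C,c>0$ depend only on the unperturbed model. They never depend on the region, the field, or the parameters $\epsilon,T,\delta,t,\kappa$ below.

### A.1. Peierls condition

**Definition A.1** (Peierls condition). *Spins take values in a finite set $\mathcal S$ containing the labels $1,\dots,p$, with $p\ge2$. A site $x$ is $a$-correct if $\sigma$ equals the label $a$ throughout $Q_x$. It is incorrect if this holds for no label. The classical energy is $\sum_x\Phi_x$, where $\Phi_x$ is a translation-invariant function of $\sigma|_{Q_x}$ that vanishes at correct sites. We assume that for some $\tau>0$,*

$$\sum_x\Phi_x(\sigma)\ge\tau\,\#\{\text{incorrect sites}\}\tag{A1}$$

*whenever $\sigma$ equals a label outside a finite set.*

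This is the standard hypothesis of Pirogov–Sinai theory. Longer finite ranges and periodic ground states reduce to it by grouping sites into blocks.

### A.2. Contours

**Definition A.2** (Contour). *Let $\sigma$ equal the label $a$ outside a finite set. A contour $\gamma$ of $\sigma$ is a connected component $\Gamma$ of its incorrect sites, together with the restriction of $\sigma$ to $N=\{x:\operatorname{dist}(x,\Gamma)\le2\}$. Its size is $\ell=|\Gamma|$. Its hull $B$ is the union of $\Gamma$ and the finite components of $\Gamma^c$.*

We use three standard facts [17].

1. In each component of $\Gamma^c$, the sites adjacent to $\Gamma$ form a connected set of correct sites. Their common label is called the label of the component, and $\sigma$ equals it on the part of the component in $N$.
2. The sites outside all hulls are $a$-correct and form a connected set. Every other site lies in the hull of a contour whose infinite component has label $a$.
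3. At most $e^{C\ell}$ contours of size $\ell$ have a given site in their hull.

Let $B_r$ be the union of the finite components with label $r$. The sets $B$ and $B_r$ are solid, and $b(B),b(B_r)\le C\ell$. Filling each component with its label gives a configuration $\sigma^\gamma$ whose only contour is $\gamma$. Applying (A1) to it shows that $\sum_{x\in\Gamma}\Phi_x(\sigma)\ge\tau\ell$.

A configuration is *allowed for $(A,a)$* if it equals $a$ on $\partial A\cup A^c$. If $A$ is solid, every hull of such a configuration lies in $A$ and contains no site adjacent to $A^c$.

## Appendix B: Free energies and quantum bottlenecks

### B.1. The perturbed model

**Definition B.1** (Perturbed Hamiltonian). *Each site carries $\mathbb C^{\mathcal S}\otimes\mathbb C^m$, with the spin $\sigma_x$ diagonal in the first factor. Let $V_x$ be Hermitian operators on the cubes $Q_x$, iid up to translation. We assume only that $v_x=\|V_x\|$ obeys*

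$$\mathbb E\,e^{v_x^2/\epsilon^2}\le2.\tag{B1}$$

*A field is a function $h:\mathcal S\to[-\frac12,\frac12]$ supported on $\{1,\dots,p-1\}$, and $|h|$ is its supremum norm. For finite $A$, let $H_A^a$ be the compression of*

$$\sum_{x:\,Q_x\subset A}(\Phi_x+V_x)-\sum_{x\in A}h(\sigma_x)\tag{B2}$$

*to the subspace where $\sigma=a$ on $\partial A$. Put $F_a(A)=-T\log\operatorname{Tr}e^{-H_A^a/T}$.*

At $T=0$, $F_a(A)$ is the lowest eigenvalue and the Gibbs state is the uniform mixture of ground states. Note that $\mathbb Ev_x\le\epsilon$ and that $V_x$ need not have mean zero.

### B.2. Four properties

Appendix C uses only the following properties, which the Potts model will share.

**Definition B.2** (Admissible family). *Let $\omega_x$ be iid disorder variables, with sizes $v_x=v(\omega_x)\ge0$ obeying (B1). For each finite $A$, label $a$ and field $h$, suppose we are given a random number $F_a(A)$ and a random probability distribution on allowed configurations. Both are translation covariant, and $F_a(\emptyset)=0$. Write $\bar F=\mathbb EF$, and let $\pi_a^A(y)$ be the probability that $y$ lies in some hull. The family is admissible at temperature $T$ if the following hold.*

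**(F1)** *Locality. $F_a(A)$ depends only on $(\omega_x)_{x\in A}$. Replacing $\omega_x$ by $\omega_x'$ changes it by at most $v(\omega_x)+v(\omega_x')$. Its mean is continuous in $h$, and $|\bar F_a(\{x\})+h(a)|\le C(\epsilon+T)$.*

**(F2)** *Gluing. For disjoint $X,Y$,*

$$F_a(X\cup Y)\le F_a(X)+F_a(Y)+\sum_{x:\ Q_x\text{ meets both }X\text{ and }Y}v_x.$$

**(F3)** *Cutting. For solid $D$ there are translation-covariant numbers $u_a^D(y)$, $y\in D$, with sum $\bar F_a(D)$, such that for all $X\subset D$,*

$$\bar F_a(X)\le\sum_{y\in X}u_a^D(y)+C\Big(\epsilon+T+\max_{y\in D}\mathbb E\pi_a^D(y)\Big)\,b(X,D\setminus X).$$

**(F4)** *Bottleneck. Let $\Lambda$ be solid. Let $\gamma$ be a contour of some configuration allowed for $(\Lambda,a)$, with label $a$ on the infinite component. Put $O=\Lambda\setminus B$ and*

$$\Delta_\gamma=\tau\ell+F_a(O)+\sum_rF_r(B_r)-F_a(\Lambda),\qquad w_\gamma=\sum_{\operatorname{dist}(x,\Gamma)\le3}v_x.$$

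*Then for $1\le t\le1/T$, the probability that $\gamma$ occurs is at most*

$$\exp\big[C\ell-t(\Delta_\gamma-|h|\ell)+e^{Ct}w_\gamma\big].$$

In this language, the QPC for $\gamma$ is a lower bound on $\Delta_\gamma$ proportional to $\ell$.

**Theorem B.3.** *The model of Definition B.1 is admissible, with $\omega_x=V_x$ and with the spin distribution of its Gibbs state.*

*Proof.* We use the variational principle $F=\min_\rho[\operatorname{Tr}\rho H-TS(\rho)]$, where $S$ is the von Neumann entropy. It gives (F1) at once, since $F_a(\{x\})=-h(a)-T\log m$.

*(F2).* Use the product of the Gibbs states on $X$ and $Y$ as a trial state. It is allowed because $\partial(X\cup Y)\subset\partial X\cup\partial Y$. A cube in $X\cup Y$ that meets both sets lies in $\partial X\cup\partial Y$. Its classical term therefore vanishes, and its quantum term is at most $v_x$.

*(F3).* Let $\rho$ be the Gibbs state for $(D,a)$. Order $D$ lexicographically, and let $s_y$ be the entropy of site $y$ conditional on the earlier sites. Strong subadditivity [18] says that conditioning on more sites lowers the conditional entropy. Hence $S(\rho_X)\ge\sum_{y\in X}s_y$, with equality for $X=D$. Let $e_y$ be the expectation in $\rho$ of the terms of (B2) indexed by $y$, and set $u_a^D(y)=\mathbb E(e_y-Ts_y)$.

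Let $I$ be the set of sites of $X$ within distance 2 of $D\setminus X$. Then $|I|\le b(X,D\setminus X)$ and $\partial X\subset I\cup\partial D$. Take $\rho_X$, discard the spins on $I$, and replace them by $a$. This gives a trial state for $(X,a)$ with entropy at least $S(\rho_X)-|I|\log|\mathcal S|$.

Its energy differs from $\sum_{y\in X}e_y$ only through the at most $3^d|I|$ sites $y\in X$ whose cubes meet $I$. At such a site the quantum term changes by at most $2v_y$. The diagonal terms change by at most $C$, and do not change if $y$ was $a$-correct. The latter event has probability at least $1-\pi_a^D(y)$. Averaging over the disorder gives (F3).

*(F4).* The idea is that of [12]: leaving the sector that contains $\gamma$ takes many steps, each of which gains only bounded energy. We implement it with Hölder's inequality for Schatten norms, a tool used in quantum Peierls arguments since [19]. Take $T=1/\beta>0$; the case $T=0$ follows by letting $T\downarrow0$ in the final bound.

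Write $H=H_\Lambda^a=H'+W$, where $W$ collects the terms $V_x$ whose cubes meet $N$. Then $\|W\|\le w_\gamma$, and $H'$ commutes with all spins in $N$. Let $P_n$ project onto the spin patterns on $N$ that differ from that of $\gamma$ in at most $3^dn$ sites. Thus $P_0$ is the event that $\gamma$ occurs, and

$$P_nW=P_nWP_{n+1}.\tag{B3}$$

Let $F'$ be the free energy of $H'$ on the range of $P_0$. There $H'$ splits into operators on $\Gamma$, $O$ and the $B_r$. On $O$ and $B_r$ these are $H_O^a$ and $H_{B_r}^r$, with the terms $V_x$ meeting $N$ removed. Hence

$$F'\ge(\tau-|h|-T\log m)\ell+F_a(O)+\sum_rF_r(B_r)-w_\gamma.\tag{B4}$$

Changing one spin of the pattern changes $H'$ by at most $C$ in norm, so

$$\operatorname{Tr}P_ne^{-\beta H'}\le|\mathcal S|^{|N|}e^{-\beta(F'-Cn)}.\tag{B5}$$

The $n$th term of the Dyson series for $P_0e^{-tH}$ is, up to sign, an integral over $t_0+\dots+t_n=t$ of

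$$P_0e^{-t_0H'}\,W\,P_1e^{-t_1H'}\cdots W\,P_ne^{-t_nH'},$$

where we used (B3). By Hölder's inequality with exponents $\beta/t_i$, its Schatten $(\beta/t)$-norm is at most $w_\gamma^n(\operatorname{Tr}P_ne^{-\beta H'})^{t/\beta}$. The integration region has volume $t^n/n!$. Summing over $n$, using (B5) and $t\le\beta$, gives

$$\|P_0e^{-tH}\|_{\beta/t}\le|\mathcal S|^{|N|}\exp\big(-tF'+te^{Ct}w_\gamma\big).\tag{B6}$$

One more application of Hölder's inequality gives

$$\frac{\operatorname{Tr}P_0e^{-\beta H}}{\operatorname{Tr}e^{-\beta H}}\le e^{tF_a(\Lambda)}\,\|P_0e^{-tH}\|_{\beta/t}.$$

With (B4), (B6) and $|N|\le5^d\ell$, this proves (F4). ∎

## Appendix C: Phase coexistence in the presence of disorder

We now fix an admissible family. For a set $Y$, write $\omega_Y=(\omega_x)_{x\in Y}$.

### C.1. Fluctuations

The next proposition is the only place where $d\ge3$ matters. The coarse-graining is that of [14], which was combined with concentration of measure in [7].

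**Proposition C.1.** *Let $G$ be a function of finitely many $\omega_x$ with the bounded-difference property in (F1). For finite $Y$, define either*

$$M(Y)=\mathbb E[G\mid\omega_Y]-\mathbb EG\qquad\text{or}\qquad M(Y)=G-\mathbb E[G\mid\omega_{Y^c}].$$

*Fix a site $z$ and $\kappa>0$. Consider the event that every possible contour with $z$ in its hull obeys*

$$|M(B)|\le\kappa\ell,\qquad\max_r|M(B_r)|\le\kappa\ell,\qquad w_\gamma\le\kappa\ell.$$

*Its probability tends to 1 as $\epsilon/\kappa\to0$, uniformly in $G$ and $z$.*

*Proof.* By (B1), $\mathbb Ee^{v_x/\epsilon}\le3$. Hence $\mathbb P(w_\gamma>\kappa\ell)\le e^{C\ell-\kappa\ell/\epsilon}$, and a union bound handles $w_\gamma$.

Revealing variables one at a time writes $\mathbb E[G\mid\omega_{Y\cup Z}]-\mathbb E[G\mid\omega_Y]$ as a sum of at most $|Z|$ martingale differences. The one at $x$ is bounded by $v_x+\epsilon$. By (B1), its conditional moment generating function at $\lambda$ is at most $e^{C\lambda^2\epsilon^2}$. Comparing two conditioning sets through their intersection gives, for either choice of $M$,

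$$\mathbb P\big(|M(Y)-M(Y')|>s\big)\le4\exp\Big(-\frac{cs^2}{\epsilon^2|Y\triangle Y'|}\Big).\tag{C1}$$

Also $M(\emptyset)=0$.

Fix $\ell$, and let $Y$ be $B$ or some $B_r$. Each nearest-neighbor edge leaving $Y$ has an endpoint in $\Gamma$, so there are at most $2d\ell$ such edges. Let $Y^k$ be the union of the dyadic cubes of side $2^k$ that are at least half filled by $Y$. Thus $Y^0=Y$.

For a box $R$ with sides at most $2^{k+1}$, joining pairs of sites by coordinate paths gives

$$\min(|Y\cap R|,|R\setminus Y|)\le C2^k\,\#\{\text{edges of }R\text{ leaving }Y\}.\tag{C2}$$

Applied to each dyadic cube, (C2) gives $|Y\triangle Y^k|\le C2^k\ell$. Applied to the two cubes sharing a boundary face of $Y^k$, it shows that they contain at least $c2^{k(d-1)}$ edges leaving $Y$. So $Y^k$ has at most $C\lambda\ell$ boundary faces, where $\lambda=2^{-k(d-1)}$. In particular, $Y^k$ is empty unless $2^k\le C\ell^{1/2}$.

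We next count the possible sets $Y^k$, each of which is determined by its boundary faces. Encode a face by a site of $\Gamma$ in one of its two cubes, and one of $2d$ directions. List these sites in the order of a depth-first tour of $\Gamma$. Starting from $z$, the successive displacements have total length at most $3\ell$. The number of encodings with $n$ faces is therefore at most

$$(2d)^ne^{3\lambda\ell}\Big(\sum_{y\in\mathbb Z^d}e^{-\lambda|y|}\Big)^n\le e^{3\lambda\ell}(C\lambda^{-d})^n.$$

Summing over $n\le C\lambda\ell$, the number $\mathcal N_k$ of possible sets obeys

$$\log\mathcal N_k\le C(k+1)\ell\,2^{-k(d-1)}\le C\ell\,2^{-k}(k+1)^{-4},\tag{C3}$$

where the last step uses $d\ge3$.

If $|M(Y)|>\kappa\ell$, then $|M(Y^k)-M(Y^{k+1})|>\kappa\ell/[2(k+1)^2]$ for some $k$ with $2^k\le C\ell^{1/2}$. By (C1), the probability of this for a given $k$ and any $Y$ is at most

$$4\,\mathcal N_k\mathcal N_{k+1}\exp\big[-c(\kappa/\epsilon)^2\ell\,2^{-k}(k+1)^{-4}\big].$$

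For small $\epsilon/\kappa$, (C3) bounds this by $4\exp[-c(\kappa/\epsilon)^2\ell^{1/3}]$. The sum over $k$ and $\ell$ tends to zero as $\epsilon/\kappa\to0$. ∎

### C.2. Tuning the field

Fix a small $\delta>0$ and suppose $\epsilon,T\le\delta$. Call a solid set $A$ **stable** at the field $h$ if

$$\mathbb E\pi_a^A(y)\le\delta\qquad\text{for all labels }a\text{ and all }y\in A.$$

Let $D$ be stable and $X\subset D$. Applying (F3) to both $X$ and $D\setminus X$ gives

$$\bar F_a(X)+\bar F_a(D\setminus X)\le\bar F_a(D)+C\delta\,b(X,D\setminus X).\tag{C4}$$

Combining (F3) with (F2) gives the two-sided estimate

$$\Big|\bar F_a(X)-\sum_{y\in X}u_a^D(y)\Big|\le C\delta\,b(X,D\setminus X).\tag{C5}$$

Let $\Lambda_j$ be a cube of side $2^j$, and put $f_a^j=\bar F_a(\Lambda_j)/|\Lambda_j|$. The truncation in the next proof plays the role of Zahradník's truncated free energies [9].

**Proposition C.2.** *There is a field $h_*$ with $|h_*|\le C\delta$ and the following property. If $\Lambda_0,\dots,\Lambda_j$ are stable at $h_*$, then there is a number $f$ with $|f|\le C\delta$ such that*

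$$\big|\bar F_a(Y)-f|Y|\big|\le C\delta\,b(Y)\tag{C6}$$

*for every label $a$ and every stable $Y$ with $|Y|\le2^{(j+1)d}$.*

*Proof.* First let $h$ be any field at which $Y$ and $\Lambda_j$ are stable. Tile $\mathbb Z^d$ by translates $D$ of $\Lambda_j$, with a uniformly random offset.

By (C5) in $Y$, the sum $\sum_D\bar F_a(Y\cap D)$ differs from $\bar F_a(Y)$ by at most $C\delta\sum_Db(Y\cap D,Y\setminus D)$. The average of this error over offsets is at most $C\delta2^{-j}|Y|$.

By (C5) in each $D$, the same sum differs from $\sum_D\sum_{y\in Y\cap D}u_a^D(y)$ by at most $C\delta\,b(Y)$. The latter quantity averages to $f_a^j|Y|$, because each site occupies every position in its tile equally often. Therefore

$$\big|\bar F_a(Y)-f_a^j|Y|\big|\le C\delta\big(b(Y)+2^{-j}|Y|\big).\tag{C7}$$

In particular, there is a constant $C_1$ such that $|f_a^{j+1}-f_a^j|\le C_1\delta2^{-j}$ whenever $\Lambda_j$ and $\Lambda_{j+1}$ are stable.

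Put $g_j(h)=(f_a^j-f_p^j)_{a<p}$. Let $\chi_j$ truncate each coordinate to the interval $[-2C_1\delta2^{-j},\,2C_1\delta2^{-j}]$. By (F1), the map

$$h\longmapsto h+g_0(h)+\sum_{i\ge0}\chi_i\big(g_{i+1}(h)-g_i(h)\big)\tag{C8}$$

is continuous and has norm at most $C\delta\le\frac12$. Brouwer's theorem gives a fixed point $h_*$.

Suppose $\Lambda_0,\dots,\Lambda_j$ are stable at $h_*$. Then the truncations with $i<j$ have no effect, and the fixed-point equation reads

$$g_j=-\sum_{i\ge j}\chi_i(g_{i+1}-g_i).$$

Thus $|g_j|\le C\delta2^{-j}$. Take $f=f_p^j$. It obeys $|f|\le C\delta$, by (F1) and the bound on increments. Finally, $2^{-j}|Y|\le2|Y|^{1-1/d}\le Cb(Y)$, so (C7) implies (C6). ∎

### C.3. Coexistence

**Theorem C.3** (Robustness of phase coexistence). *Let $d\ge3$. For every $\delta>0$ there are $\epsilon_0,T_0>0$, depending only on $\delta$ and the unperturbed model, with the following property. For every admissible family with $\epsilon\le\epsilon_0$ and $0\le T\le T_0$, there is a field $h_*$ with $|h_*|\le C\delta$ at which every solid set is stable. In particular, for every label $a$, solid $\Lambda$ and $z\in\Lambda$,*

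$$\mathbb E\,\mathrm{Prob}_{\Lambda,a}(\sigma_z=a)\ge1-\delta.$$

*Proof.* We may assume $\delta$ is small, and we take $\epsilon_0,T_0\le\delta$. Use the field of Proposition C.2, and argue by induction on $n=|\Lambda|$. A single site is stable because its spin is frozen.

Let $n\ge2$, and let $j$ be largest with $2^{jd}<n$. By induction, (C6) holds for all solid sets with fewer than $n$ sites. Let $\Lambda'$ be $\Lambda$ without its lexicographically largest site. This set is solid, hence stable, and it contains every hull that can occur in $\Lambda$.

Fix $a$ and $z$, and define

$$M_0(Y)=F_a(\Lambda)-\mathbb E[F_a(\Lambda)\mid\omega_{Y^c}],\qquad M_r(Y)=\mathbb E[F_r(\Lambda')\mid\omega_Y]-\bar F_r(\Lambda').$$

Let $\gamma$ be as in (F4), with $z$ in its hull. When we use (F2) below, every cube meeting both pieces also meets $\Gamma$. The error is therefore at most $w_\gamma$, and any conditional expectation of it is at most $w_\gamma+C\epsilon\ell$.

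*Outside the contour.* Apply (F2) to $\Lambda=O\cup B$ and average over $\omega_B$. Since $F_a(O)$ does not depend on $\omega_B$, and by (C6),

$$F_a(O)-F_a(\Lambda)\ge-M_0(B)-f|B|-w_\gamma-C\delta\ell.\tag{C9}$$

*Inside the contour.* Apply (F2), with label $r$, to $\Lambda'=B_r\cup(\Lambda'\setminus B_r)$. Averaging over the disorder outside $B_r$ gives

$$F_r(B_r)\ge M_r(B_r)+\bar F_r(\Lambda')-\bar F_r(\Lambda'\setminus B_r)-w_\gamma-C\epsilon\ell.$$

Since $\Lambda'$ is stable, (C4) and (C6) yield

$$F_r(B_r)\ge M_r(B_r)+f|B_r|-w_\gamma-C\delta\ell.\tag{C10}$$

*The quantum Peierls condition.* Add (C9) and (C10) over $r$. The volume terms cancel up to $f\ell$, because $|B|=\ell+\sum_r|B_r|$. Let $\mathcal G$ be the event that the conclusion of Proposition C.1 holds for each of $M_0,\dots,M_p$. On $\mathcal G$, all these contours obey

$$\Delta_\gamma-|h_*|\ell\ge\big[\tau-C\delta-2(p+1)\kappa\big]\ell\ge\tfrac12\tau\ell,\tag{C11}$$

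provided $C\delta\le\tau/4$ and $2(p+1)\kappa\le\tau/4$.

*The Peierls sum.* Suppose also that $1\le t\le1/T$ and $\kappa e^{Ct}\le1$. By (F4) and the facts in Appendix A.2, on $\mathcal G$ we have

$$\pi_a^\Lambda(z)\le\sum_{\ell\ge1}e^{(C-t\tau/2)\ell}.$$

We now fix the parameters in order. Choose $t\ge1$ so that this sum is at most $\delta/2$, and set $T_0=\min(\delta,1/t)$. Choose $\kappa$ to satisfy its two conditions. Then choose $\epsilon_0$ by Proposition C.1 so that $\mathbb P(\mathcal G^c)\le\delta/2$. None of these choices depends on $\Lambda$. It follows that $\mathbb E\pi_a^\Lambda(z)\le\delta$, which closes the induction. ∎

**Corollary C.4** (First-order transition). *For the model of Definition B.1, the quenched free energy $\mathfrak f(h)=\lim_jf_a^j(h)$ exists, is concave, and does not depend on $a$. Under the conditions of Theorem C.3, for each $r<p$, its left and right derivatives in $h(r)$ at $h_*$ differ by at least $1-2\delta$.*

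*If $p=2$, and a permutation of $\mathcal S$ exchanging the labels preserves $\Phi$ and the law of $V_x$, then one may take $h_*=0$.*

*Proof.* By (F2), $f_a^{j+1}\le f_a^j+C\epsilon2^{-j}$. The sequence is bounded, so it converges. Changing $a$ alters only boundary terms, and concavity is inherited from finite volume.

Raise $h_*(r)$ by $s$, and use the Gibbs states at $h_*$ as trial states. For $s>0$, boundary condition $r$ shows that $\mathfrak f$ changes by at most $-(1-\delta)s$. For $s<0$, boundary condition $p$ shows that it changes by at most $\delta|s|$. So the right derivative is at most $-1+\delta$, and the left derivative is at least $-\delta$.

In the symmetric case $g_j(0)=0$ for all $j$, so $0$ is a fixed point of (C8). ∎

## Appendix D: The random-bond Potts model

**Theorem D.1.** *For $d\ge3$ there are $\epsilon_1>0$ and $q_0$ with the following property. Consider the $q$-state Potts model $H=-\sum_{e=\{x,y\}}J_e\mathbf 1(s_x=s_y)$ on nearest-neighbor edges, with $q\ge q_0$ and iid couplings $J_e\in[1-\epsilon_1,1+\epsilon_1]$. There is an inverse temperature $\beta_*$ at which the quenched energy per site jumps by at least $d/2$.*

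*Proof.* We use the random-cluster representation, as in the clean case [15]. A configuration has weight $q^{\#\text{clusters}}\prod_{e\text{ open}}(e^{\beta J_e}-1)$.

*Setup.* Let site $x$ own the $d$ edges $\{x,x+e_i\}$. Its spin $\sigma_x\in\{0,1\}^d$ records which of them are open. Label 1 is "all open" and label 2 is "all closed". Put $\beta=(1+h)\log q/d$ with $|h|\le\frac12$, and write

$$\log_q(e^{\beta J_e}-1)=(1+h)/d+V_e.$$

For $\epsilon_1\le\frac12$ and large $q$, the edges owned by a site obey $\sum|V_e|\le2\epsilon_1$. We take $v_x=2\epsilon_1$, $\epsilon=4\epsilon_1$, and let $T=1/\log q$ play the role of temperature.

For a non-isolated vertex $y$, let $c_y$ be its number of closed edges divided by $2d$. Let $\nu_y$ be the inverse size of its open cluster, with $1/\infty=0$. Set $c_y=\nu_y=0$ for isolated $y$, and define

$$U(\sigma)=\sum_y(c_y-\nu_y).$$

Up to a constant, $U$ is minus the number of finite clusters, minus $1/d$ times the number of open edges. So the weight of a configuration allowed for $(A,a)$ is proportional to $q^{-E}$, where

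$$E=U(\sigma)-\sum_{e\text{ open, owned by }A}(h/d+V_e).$$

Define $F_a(A)=-\log_q\sum_\sigma q^{-E}$. Property (F1) is immediate. We check the others with constants independent of $q$.

*Peierls condition.* Call a finite cluster with at least two vertices an *island*. An island has at least $4d-2\ge3d$ closed edges leaving it, and $\nu_y$ sums to 1 on it. Hence $U\ge\frac13\sum_yc_y$.

Call a vertex *mixed* if it has both open and closed edges. Mixed vertices are incorrect, and every incorrect site has a mixed vertex within distance 2. Thus $U$ obeys (A1) with $\tau=1/(6d\cdot5^d)$.

*Additivity.* We claim that

$$U(\sigma)=\sum_\gamma U(\sigma^\gamma).\tag{D1}$$

This is clear for $\sum_yc_y$, which is a sum over mixed vertices. Count each island at its *top*, meaning its lexicographically largest vertex, which is mixed. It suffices to show that $x\in\Gamma$ is the top of an island in $\sigma$ exactly when it is one in $\sigma^\gamma$.

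An open path from $x$ cannot enter a component of $\Gamma^c$ with label 2. In a component with label 1, the sites adjacent to $\Gamma$ are joined by open edges common to both configurations. So the cluster of $x$ has the same intersection with $\Gamma$, and enters the same components, in both.

If the cluster enters the infinite component, it contains a vertex larger than all of $\Gamma$, and $x$ is not a top in either configuration. Otherwise it is finite. The top $y$ of any component that it enters is joined to $y+e_1\in\Gamma$. So the top of the cluster lies in $\Gamma$ and is the same in both configurations. This proves (D1).

*(F2) and (F4).* Joining allowed configurations on disjoint sets takes the union of their contours. By (D1), $F_a(X\cup Y)\le F_a(X)+F_a(Y)$.

Similarly, a configuration containing $\gamma$ is determined by allowed configurations on $(O,a)$ and on the $(B_r,r)$. Its other contours are theirs. Since $U(\sigma^\gamma)\ge\tau\ell$, the probability of $\gamma$ is at most $q^{-(\Delta_\gamma-|h|\ell-w_\gamma)}$. A probability does not decrease when raised to the power $tT\le1$, so (F4) follows.

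*(F3).* Repeat the proof in Theorem B.3 with Shannon entropy. Take $e_y$ to be the expectation of $c_y-\nu_y$ plus the edge terms owned by $y$. The trial configuration $\sigma'$ equals $\sigma$ on $X\setminus I$ and equals $a$ elsewhere. Only the estimate on $U$ is new.

Let $Z$ count the sites $y\in X$ that lie in a hull of $\sigma$ and whose cubes meet $I$. Then $\sum_yc_y(\sigma')\le\sum_{y\in X}c_y(\sigma)+Z$. By fact 2, every vertex of an island lies in a hull. So an island of $\sigma$ that meets $X$ either contains a site counted by $Z$, or is also an island of $\sigma'$. Therefore

$$U(\sigma')\le\sum_{y\in X}\big(c_y(\sigma)-\nu_y(\sigma)\big)+2Z.$$

The mean of $Z$ is at most $3^d|I|\max_y\mathbb E\pi_a^D(y)$, which gives (F3).

*Latent heat.* Theorem C.3 with $\delta=1/10$ now gives a value $\beta_*$, for small $\epsilon_1$ and large $q$. The two labels correspond to Potts models with fixed and with free boundary spins.

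With fixed boundary spins, an edge at a site outside all hulls is open, so its endpoint spins agree. With free boundary spins, such a site is isolated, so they agree with probability $1/q$. The mean of $-H$ per site is thus asymptotically at least $d(1-\epsilon_1)(1-\delta)$ in the first case. It is at most $d(1+\epsilon_1)(\delta+1/q)$ in the second.

These means are the $\beta$-derivatives of two convex finite-volume quenched pressures with the same limit. The one-sided derivatives of that limit at $\beta_*$ therefore differ by at least

$$d(1-\epsilon_1)(1-\delta)-d(1+\epsilon_1)(\delta+1/q),$$

which exceeds $d/2$ for small $\epsilon_1$ and large $q$. ∎
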